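\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\GL}{\mathrm{GL}^+(2,\R)}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\VT}{\mathrm{VT}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{Area}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Veech surfaces and thin closed geodesics}
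\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study closed Teichm\"uller geodesics that remain in the thin part of an orbit closure of translation or half-translation surfaces. We prove that arbitrarily thin closed geodesics exist in every orbit closure other than that of a Veech surface. In complex dimension $h$, there are at least a constant times $e^{(h-1)R}/R$ of them of length at most $R$, and the entropy at infinity is exactly $h-1$.

In rank at least two, the geodesics can be kept outside any compact subset of the moduli space of Riemann surfaces. This extends a theorem of Hamenst\"adt from strata to orbit closures.

The construction starts from a small virtual triangle, found by the continuity argument of Forester, Tang, and Tao.
\end{abstract}

\section{Introduction}

Fix a stratum $Q$ of translation or half-translation surfaces of genus $g$ with $p$ marked points, and let $Q_1$ be its unit area locus. The \emph{systole} $\sys(x)$ of $x\in Q$ is the length of its shortest saddle connection. By an \emph{orbit closure} we mean the closure $M$ of a $\GL$--orbit in $Q$. By work of Eskin, Mirzakhani, and Mohammadi \cite{EMM15}, $M$ is locally linear in period coordinates, of some complex dimension $h\geq2$. The case $h=2$ is that of a Veech surface, and $M$ is then called a \emph{Teichm\"uller curve}.

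A \emph{closed geodesic} in $M$ is a periodic orbit of the flow $g_t=\mathrm{diag}(e^t,e^{-t})$ on $M_1=M\cap Q_1$. We call it \emph{$\epsilon$--thin} if $\sys<\epsilon$ at every one of its points. On a finite area hyperbolic surface no closed geodesic stays in a cusp, so a Teichm\"uller curve has no $\epsilon$--thin closed geodesics once $\epsilon$ is small.

Strata behave differently. Hamenst\"adt \cite{Ham24} showed that in a component of a stratum with $3g-3+p\geq5$ and poles at all marked points, the closed geodesics avoiding any given compact subset of moduli space have exponential growth rate at least $h-1$. Eskin and Mirzakhani \cite{EMi11} for the principal stratum, and Eskin, Mirzakhani, and Rafi \cite{EMR19} for all strata, proved the matching upper bound as the compact set grows.

This leaves the problem of deciding which orbit closures behave like strata and which like Teichm\"uller curves. To our knowledge, even the existence of thin closed geodesics has been open for a general orbit closure. Our first result solves this problem.

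\begin{theorem}\label{main}
An orbit closure $M$ contains an $\epsilon$--thin closed geodesic for every $\epsilon>0$ if and only if it is not a Teichm\"uller curve. In that case, for each $\epsilon>0$ there is $c>0$ such that, for all large $R$, at least
\[
c\,e^{(h-1)R}/R
\]
closed geodesics in $M$ are $\epsilon$--thin and have length at most $R$.
\end{theorem}

Smillie and Weiss \cite[Theorem 1.3]{SW10} characterized Veech surfaces by the existence of a compact set meeting every geodesic in the $\SL$--orbit. Theorem \ref{main} says that it suffices to test the closed geodesics of the orbit closure. Directions on a single surface whose geodesics spend most of their time in the thin part have been studied in \cite{AAE21,AM22}; those results do not produce closed geodesics.

A short saddle connection need not make the underlying Riemann surface degenerate. In higher rank (defined in Section \ref{sec:orbit}) we can arrange that it does.

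\begin{theorem}\label{moduli}
Let $M$ be an orbit closure of rank at least two, and let $K$ be a compact subset of the moduli space $\mathcal{M}_{g,p}$ of Riemann surfaces. There is $c>0$ such that, for all large $R$, at least $c\,e^{(h-1)R}/R$ closed geodesics in $M$ of length at most $R$ have projections disjoint from $K$.
\end{theorem}

The strata treated in \cite{Ham24} all have rank at least two, so we recover that theorem with a more precise count. The assumption on the rank cannot simply be omitted; see Remark \ref{rankone}.

Next we show that the exponent is correct. For a compact set $K'\subset M_1$, let $\mathcal{N}(R,\epsilon,K')$ count the $\epsilon$--thin closed geodesics in $M$ that have length at most $R$ and meet $K'$. Define the \emph{entropy at infinity} of $M$ by
\[
h_\infty(M)=\lim_{\epsilon\to0}\ \sup_{K'}\ \limsup_{R\to\infty}\ \frac1R\log\mathcal{N}(R,\epsilon,K').
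\]

\begin{theorem}\label{entropy}
If $M$ is not a Teichm\"uller curve then $h_\infty(M)=h-1$.
\end{theorem}

The upper bound here concerns geodesics meeting a fixed compact set. For strata, \cite{EMR19} removes this restriction. We do not remove it for general $M$.

Finally, we determine exactly how thin a closed geodesic can be. The \emph{virtual triangle area spectrum} $\VT(q)$ is the set of numbers $\abs{v\wedge w}$, where $v,w$ are holonomy vectors of saddle connections on $q$.

\begin{theorem}\label{threshold}
Let $M$ be the orbit closure of $q\in Q_1$. Then
\[
\inf_{\sigma}\ \max_{x\in\sigma}\ \sys(x)^2=\inf\big(\VT(q)-\{0\}\big),
\]
where $\sigma$ ranges over the closed geodesics in $M$. For each $\epsilon>0$, all but finitely many orbit closures in $Q$ contain an $\epsilon$--thin closed geodesic.
\end{theorem}

Our starting point is an idea of Forester, Tang, and Tao \cite{FTT18}. An $\SL$--invariant area that varies continuously on an orbit closure, and vanishes somewhere without vanishing identically, must take all small positive values. They use this to show that $\VT(q)$ is dense near zero when $q$ is not a Veech surface, strengthening the no-small-virtual-triangles theorem of \cite{SW10}. We apply the idea to pairs of saddle connections and to pairs of cylinders; see Proposition \ref{small}.

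The new step turns one small virtual triangle into many thin closed geodesics. Normalize its two sides to be horizontal and vertical, both of length $\epsilon$. From nearby surfaces, the geodesic flow makes long excursions during which the vertical side stays short. Such an excursion is, up to a small error, a long horocycle segment followed by a quarter turn. By recurrence of the horocycle flow, about $e^{(h-1)T}$ excursions of length $T$ end near the initial surface turned through a right angle; see Proposition \ref{excursion}. The two sides have then exchanged roles, so we may repeat the process and close up the resulting path. No classification of orbit closures or description of their boundaries is needed.

\section{Background}

\subsection{Surfaces and periods}

Let $\Sigma$ be the set of zeros, poles, and marked points, which we assume to be non-empty. Saddle connections have their endpoints in $\Sigma$. The sets $\{\sys\geq\epsilon\}$ are compact and exhaust $Q_1$.

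Let $\widetilde Q$ be the space of marked surfaces over $Q$. The group $\Mod$ of changes of marking acts on it properly discontinuously, commuting with $\GL$. For half-translation surfaces we mark the orientation double cover, together with a square root of the differential, and use only anti-invariant cohomology. Saddle connections and cylinders are then replaced by their lifts, while area is measured downstairs. With this convention the two cases can be treated together.

Write $\Phi(x)=a+ib$ for the relative period class of $x\in\widetilde Q$, with $a$ and $b$ real. Let $\pi$ be the projection from relative to absolute cohomology. Let $\pair{\cdot}{\cdot}$ be the pullback under $\pi$ of the intersection pairing, scaled so that $\pair ab=\area(x)$.

A \emph{strand} is an oriented saddle connection or an oriented core curve of a cylinder. Strands persist on nearby surfaces and under the action of $\GL$. A strand $v$ defines a linear functional $\xi\mapsto\xi(v)$ on cohomology, and its holonomy on $x$ is $x(v)=\Phi(x)(v)\in\C=\R^2$.

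We use the matrices
\[
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
n_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad
r=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Multiplying out shows that, for $s=e^T$ and either choice of sign,
\begin{equation}\label{bruhat}
g_T\,u_{\pm1/s}=n_{\pm1/s}\;r^{\pm1}\;n_{\pm s}.
\end{equation}

\subsection{Orbit closures}\label{sec:orbit}

We state the orbit closure theorem in terms of marked surfaces.

\begin{theorem}[\cite{EMM15}, Theorems 2.1 and 2.2]\label{EMM}
For each orbit closure $M$ there are a connected manifold $N$ properly immersed in $\widetilde Q$, a subgroup $\Gamma\leq\Mod$, and a real subspace $V$ of relative cohomology, of dimension $h$, with the following properties.
\begin{enumerate}
\item $\GL$ and $\Gamma$ act on $N$, and $\Gamma\backslash N\to Q$ is proper with image $M$.
\item $\Phi\colon N\to V\oplus iV$ is a $\Gamma$--equivariant local homeomorphism.
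\item $\Gamma$ preserves Lebesgue measure on $V$. The pullback $m$ to $N$ of Lebesgue measure on $V\oplus iV$ gives finite mass to each subset of $\Gamma\backslash N$ on which the area is bounded.
\end{enumerate}
Moreover, every closed $\SL$--invariant subset of $Q_1$ is a finite union of $\SL$--orbit closures. \qed
\end{theorem}

For $x\in N$ and $\xi\in V\oplus iV$, let $x+\xi$ denote the endpoint of the lift to $N$, starting at $x$, of the straight path from $\Phi(x)$ to $\Phi(x)+\xi$, if this lift exists. By properness, it exists whenever the path lifts to $\widetilde Q$. The operation commutes with $\Gamma$ and with $\GL$.

The \emph{rank} of $M$ is $\frac12\dim\pi(V)$.

\begin{theorem}[\cite{Wri15}, Theorem 1.10]\label{wright}
If $M$ has rank $k$, then some surface in $N$ has horizontal cylinders whose core curves span a $k$--dimensional subspace of $V^*$. \qed
\end{theorem}

\subsection{Norms}

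The norm of Avila, Gou\"ezel, and Yoccoz \cite{AGY06} is
\[
\norm\xi_x=\sup_v\frac{\abs{\xi(v)}}{\abs{x(v)}},
\]
where $v$ ranges over the saddle connections of $x$. It is a continuous, complete, $\Mod$--invariant Finsler norm on $\widetilde Q$. Along a path of length $\ell$, the norm of a fixed class changes by a factor of at most $e^\ell$ \cite[Section 5]{AG13}. Let $d$ be the induced path metric on $N$. For a closed curve $\alpha$ in the complement of $\Sigma$, let $l_\alpha(x)$ be the infimal flat length in its homotopy class there.

\begin{lemma}\label{agy}
Let $x,y\in N$ and $\xi\in V\oplus iV$.
\begin{enumerate}
\item The functions $\log\sys$ and $\log l_\alpha$ are $1$--Lipschitz.
\item If $\norm\xi_x\leq1/2$, then $x+\xi$ exists and $d(x,x+\xi)\leq2\norm\xi_x$.
\item If $d(x,y)\leq1/10$ and $\xi=\Phi(y)-\Phi(x)$, then $\norm\xi_x\leq2d(x,y)$ and $y=x+\xi$.
\item For all $t\in\R$ we have $\norm\xi_{g_tx}\leq e^{\abs t}\norm\xi_x$. Rotations are isometries of $d$, and $d(x,Ax)\to0$ uniformly in $x$ as $A\to I$ in $\GL$.
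\end{enumerate}
\end{lemma}

\begin{proof}
The functions in (i) are continuous. At each point they are realized by a chain of saddle connections, which persists nearby and gives an upper bound for the function there. The logarithmic derivative of the length of such a chain is at most the norm of the velocity. This proves (i).

For (ii), the length $\ell(s)$ of the path from $x$ to $x+s\xi$ satisfies $\ell'\leq\norm\xi_x\,e^{\ell}$. Hence $\ell\leq-\log(1-\norm\xi_x)\leq2\norm\xi_x$, and completeness gives existence.

For (iii), let $\kappa$ be a path from $x$ to $y$ of length $\ell<1/5$. Then $\norm{\Phi(\kappa(s))-\Phi(x)}_x\leq\ell e^\ell\leq2\ell$. The paths $\kappa(s)$ and $x+(\Phi(\kappa(s))-\Phi(x))$ lift the same path and have the same initial point, so they agree.

Part (iv) follows from the definition of the norm.
\end{proof}

We also use the Hodge norm $\abs{\cdot}_x$ on absolute real cohomology. Forni \cite[Section 2]{For02} showed that if $\Phi(x)=a+ib$, $\pair ca=\pair cb=0$, and $\pi(c)\neq0$, then
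\begin{equation}\label{forni}
\Big|\frac{d}{dt}\log\abs{\pi(c)}_{g_tx}\Big|\leq\Lambda(g_tx),
\end{equation}
where $\Lambda\colon Q\to[0,1)$ is a continuous function.

\subsection{Integrability and recurrence}

\begin{theorem}[\cite{EM01}]\label{integrable}
For each $L$, the number of saddle connections of length at most $L$ is integrable for every finite $\SL$--invariant measure on $Q_1$. \qed
\end{theorem}

Every cylinder has a boundary saddle connection no longer than its circumference, and a saddle connection borders at most two cylinders. So the theorem also holds for strands.

The following estimate of Athreya is needed only for the upper bound in Theorem \ref{entropy}. See also \cite{AAE21}.

\begin{theorem}[\cite{Ath06}, Section 2]\label{athreya}
For each $\theta>0$ there is $\epsilon_0>0$ with the following property. For $x\in Q_1$ and $T\geq0$, the set of rotations $\rho$ such that $\sys(g_t\rho x)<\epsilon_0$ for all $t\in[0,T]$ has Haar measure at most $C(x)e^{-(1-\theta)T}$, where $C(x)$ is bounded on compact sets. \qed
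\end{theorem}

\section{Shadowing and closing results}

The results of this section are variants of standard ones; compare \cite{AG13,EMR19,Wri14}. We give proofs because we need estimates at all times along an orbit, including the times when it is far out in the thin part.

\subsection{Shadowing}

\begin{lemma}\label{shadow}
For all $n\geq1$ and $\delta>0$ there is $\eta>0$ with the following property. Suppose $x_1,\dotsc,x_n\in N$ and $T_1,\dotsc,T_n\geq0$ satisfy $d(g_{T_j}x_j,x_{j+1})<\eta$ for $j<n$. Put $S_j=T_1+\dotsb+T_j$ and $S_0=0$. Then there is $y\in N$ such that
\[
d(g_{S_{j-1}+t}\,y,\ g_tx_j)<\delta\qquad\text{for } 1\leq j\leq n \text{ and } 0\leq t\leq T_j.
\]
\end{lemma}

\begin{proof}
We first join two orbits. Suppose $d(x,x')\leq\beta\leq1/50$, and let $\xi=\Phi(x')-\Phi(x)$. By Lemma \ref{agy}, the point $z=x+\Re\xi$ exists and equals $x'-i\Im\xi$. For $t\geq0$ we have
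\[
g_{-t}z=g_{-t}x+e^{-t}\Re\xi,\qquad g_tz=g_tx'-ie^{-t}\Im\xi.
\]
By Lemma \ref{agy}(iv), both displacements have norm at most $2\beta$. So the orbit of $z$ is within $4\beta$ of that of $x$ in negative time, and within $4\beta$ of that of $x'$ in positive time.

Now use induction on $n$. If $y'$ shadows the first $n-1$ segments with error $\delta'$, join the orbits of $g_{S_{n-1}}y'$ and $x_n$. The resulting orbit shadows all $n$ segments with error at most $\delta'+4(\delta'+\eta)$, which can be made smaller than $\delta$.
\end{proof}

\subsection{Closing}

Fix a compact set $D\subset N$. We say that an orbit segment \emph{visits $D$ $n$ times} if it lies in $\Gamma D$ at $n$ times, any two of which differ by at least $1$. For $\Phi(x)=a+ib$, put
\[
E(x)=\{c\in V:\pair ca=\pair cb=0\}.
\]
Then $V=\R a\oplus\R b\oplus E(x)$, and $E(g_tx)=E(x)$.

\begin{lemma}\label{contract}
For each $\theta>0$ and all sufficiently large $n$, the following holds. If $x$ and $g_Lx$ lie in $\Gamma D$, and the segment between them visits $D$ $n$ times, then for all $c\in E(x)$,
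\[
\norm c_{g_Lx}\leq\theta e^L\norm c_x\qquad\text{and}\qquad\norm c_x\leq\theta e^L\norm c_{g_Lx}.
\]
\end{lemma}

\begin{proof}
By symmetry it is enough to prove the first inequality. The constants $C$ and $\kappa>0$ below depend only on $D$. Let $t_1<\dotsb<t_n$ be the visiting times, let $k=\lceil n/2\rceil$, and put $x_*=g_{t_k}x$. On each interval $[t_j,t_j+1]$ we have $\Lambda\leq1-\kappa$. Hence \eqref{forni} gives
\[
\abs{\pi(c)}_{x_*}\leq Ce^{t_k-\kappa(k-1)}\norm c_x.
\]
Write $c=c_1+c_2$, where $c_1\in V$ satisfies $\norm{c_1}_{x_*}\leq C\abs{\pi(c)}_{x_*}$ and $c_2\in\ker\pi$. Lemma \ref{agy}(iv) yields
\[
\norm{c_1}_{g_Lx}\leq Ce^{L-\kappa(k-1)}\norm c_x,\qquad\norm{c_2}_{x_*}\leq Ce^{t_k}\norm c_x.
\]
The group $\Gamma$ acts on $\ker\pi$ through a finite group. So the norms on $\ker\pi$ at the points of $\Gamma D$ are uniformly comparable. Since $L-t_k\geq n-k$, we obtain
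\[
\norm{c_2}_{g_Lx}\leq Ce^{L-(n-k)}\norm c_x.
\]
Adding the bounds for $c_1$ and $c_2$ proves the lemma.
\end{proof}

\begin{proposition}\label{closing}
For each $\delta>0$ there are $n$ and $\eta>0$ with the following property. Suppose $x\in D$, $\gamma\in\Gamma$, and $L>0$ satisfy $d(g_Lx,\gamma x)<\eta$, and the segment from $x$ to $g_Lx$ visits $D$ $n$ times. Then there are $y\in N$ and $\ell$ such that
\[
g_\ell y=\gamma y,\qquad\abs{\ell-L}<\delta,\qquad d(g_ty,g_tx)<\delta\quad\text{for }0\leq t\leq L.
\]
\end{proposition}

\begin{proof}
Let $\theta>0$ be small. Apply Lemma \ref{contract} to a compact neighborhood of $D$, and choose $n$ so large that in addition $e^{-2(n-1)}<\theta$. Then $e^{-2L}<\theta$. Take $\eta<\theta$ so small that $x'=\gamma^{-1}g_Lx$ lies in this neighborhood. All implied constants depend only on $D$, and norms without subscripts are taken at $x$.

Write $\Phi(x)=a+ib$ and $\Phi(x')=a'+ib'$. Then
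\[
a'=e^L\gamma^{-1}a=a+O(\theta),\qquad b'=e^{-L}\gamma^{-1}b=b+O(\theta).
\]
Consider the operator $A=e^{-L}\gamma$ on $V$. It satisfies $Aa'=a$ and $Ab'=e^{-2L}b$. If $c\in E(x')$ then $\gamma c\in E(x)$, so
\[
\norm{Ac}\leq\theta\norm{\gamma c}_{g_Lx}=\theta\norm c_{x'}\leq2\theta\norm c.
\]
Therefore $A$ is within $O(\theta)$ of the projection onto $\R a$ along $\R b\oplus E(x)$. This projection has bounded norm, and $1$ is a simple eigenvalue of it. So $A$ has a real eigenvector $\hat a=a+O(\theta)$ with eigenvalue $1+O(\theta)$. That is, $\gamma\hat a=e^\ell\hat a$ with $\ell=L+O(\theta)$.

Similarly, $B=e^{-L}\gamma^{-1}$ satisfies $Bb=b'$, $Ba=e^{-2L}a'$, and
\[
\norm{Bc}_{x'}=e^{-L}\norm c_{g_Lx}\leq\theta\norm c\qquad\text{for }c\in E(x).
\]
So $\gamma$ has a real eigenvector $\hat b=b+O(\theta)$. Since $\gamma$ preserves the pairing and $\pair{\hat a}{\hat b}\neq0$, we have $\gamma\hat b=e^{-\ell}\hat b$.

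Put $y=x+(\hat a-a)+i(\hat b-b)$. Then
\[
g_ty=g_tx+e^t(\hat a-a)+ie^{-t}(\hat b-b).
\]
For $0\leq t\leq L$, Lemma \ref{agy}(iv) gives $\norm{e^{-t}(\hat b-b)}_{g_tx}\leq\norm{\hat b-b}=O(\theta)$ and
\[
\norm{e^t(\hat a-a)}_{g_tx}\leq\norm{e^L(\hat a-a)}_{g_Lx}=\norm{e^{L-\ell}\hat a-a'}_{x'}=O(\theta).
\]
Thus $d(g_ty,g_tx)=O(\theta)$ on $[0,L]$. It follows that $\gamma^{-1}g_\ell y$ is within $O(\theta)$ of $y$. These two points have the same periods, so they coincide by Lemma \ref{agy}(iii).
\end{proof}

\section{Thin closed geodesics}

\subsection{Small virtual triangles}

A \emph{switch of size $\epsilon$} is a unit area surface $z\in N$ together with strands $v,w$ such that $z(v)=\epsilon$ and $z(w)=i\epsilon$. If two strands on a unit area surface have holonomy vectors with $\abs{v\wedge w}=\epsilon^2>0$, then a switch of size $\epsilon$ is obtained by applying an element of $\SL$ and choosing orientations.

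The next proposition is an instance of the continuity argument of \cite{FTT18}. Part (i) is known from \cite{SW10,FTT18}; we include a proof that allows arbitrary marked points.

\begin{proposition}\label{small}
\leavevmode
\begin{enumerate}
\item If $h\geq3$, then $N$ contains arbitrarily small switches whose strands are saddle connections.
\item If $M$ has rank at least two, then $N$ contains arbitrarily small switches whose strands are core curves of cylinders.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Choose a unit area surface $x\in N$ with a triangulation by saddle connections, none of them horizontal. Write $\Phi(x)=a+ib$. Since $h\geq3$, there is $c\in V-\R b$ with $\pair cb=0$. Along the path $x+tc$ the total area is constant, and the area of each triangle is an affine function of $t$.

These functions are not all constant. Otherwise $c$ would be a multiple of $b$ on the sides of each triangle. The multiples would agree on adjacent triangles, since $b$ is non-zero on every edge, and we would have $c\in\R b$.

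So the area of some triangle decreases. The path is defined for all $t\geq0$ before the first time that one of the areas vanishes. That triangle takes all sufficiently small positive areas along the path, and two of its sides give the required switches.

(ii) By Theorem \ref{wright}, some $x\in N$ has horizontal core curves $v,w$ that are linearly independent in $V^*$. Choose $c\in V$ with $c(v)=0$ and $c(w)=1$. For small $t$, both cylinders persist on $x+itc$, and the wedge product of their holonomy vectors is $t\,x(v)$. After rescaling to unit area, this is a continuous function of $t$ that vanishes only at $t=0$.
\end{proof}

\subsection{Excursions}

\begin{proposition}\label{excursion}
Let $w$ be a strand on a unit area surface $z\in N$, with $z(w)=i\epsilon$. Fix $\eta>0$ and a sign $\pm$. There is $c>0$ such that, for every large $T_0$, there are $T\in[T_0,T_0+1]$ and a set $G\subset\Gamma$ with $\abs G\geq c\,e^{(h-1)T}$ satisfying the following. For each $\gamma\in G$ there is $x\in N$ such that
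\begin{enumerate}
\item $d(x,z)<\eta$ and $d(g_Tx,\gamma r^{\pm1}z)<\eta$,
\item $w$ persists on $x$, and has length less than $e^\eta\epsilon$ on $g_tx$ for all $t\in[0,T]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the space of pairs $(y,w')$, where $y\in N$ has area in $(1/2,2)$, and $w'$ is an upward vertical strand on $y$, of the same kind as $w$, with length in $(\epsilon/2,2\epsilon)$. Near $(y,w')$, periods identify $\mathcal P$ with an open subset of
\[
\{a+ib\in V\oplus iV: a(w')=0\}.
\]
Give this set the Lebesgue measure $\nu$ whose product with the differential of the coordinate $a(w')$ is $m$. These measures fit together to a $\Gamma$--invariant measure $\nu$ on $\mathcal P$. The flow $n_s$ acts by $(a,b)\mapsto(a,b+sa)$, so it preserves both $\mathcal P$ and $\nu$.

We claim that $\nu(\Gamma\backslash\mathcal P)<\infty$. Consider the map $((y,w'),t)\mapsto(u_ty,w')$ on $\mathcal P\times(0,1)$. It is injective, since the slope of $w'$ determines $t$. Its Jacobian with respect to $\nu\times dt$ and $m$ is $b(w')>\epsilon/2$. Its values are surfaces with a chosen strand of length less than $3\epsilon$. The claim now follows from Theorem \ref{integrable}.

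Let $O$ be a small neighborhood of $(z,w)$ in $\mathcal P$, and let $\bar O$ be its image in $\Gamma\backslash\mathcal P$. By the mean ergodic theorem,
\[
\frac1S\int_S^{2S}\nu(\bar O\cap n_{\mp s}\bar O)\,ds
\]
converges as $S\to\infty$ to the squared $L^2$ norm of the projection of $1_{\bar O}$ onto the invariant functions. This limit is positive because the total measure is finite. Taking $S=e^{T_0}$, we find $s=e^T\in[S,2S]$ with $\nu(\bar O\cap n_{\mp s}\bar O)\geq c_1$, where $c_1>0$ is independent of $T_0$. Put
\[
O_\gamma=O\cap n_{\mp s}\gamma O,\qquad G=\{\gamma\in\Gamma:O_\gamma\neq\emptyset\}.
\]
Then $\sum_{\gamma\in G}\nu(O_\gamma)\geq c_1$.

Next we bound each term of this sum. An element $\gamma\in G$ takes the class of $w$ to itself. So it preserves the hyperplane $W=\{a\in V:a(w)=0\}$, as well as Lebesgue measure on $W$. Choose a ball $B\subset V$ containing the real and imaginary periods of all points of $O$. The periods of a point of $O_\gamma$ satisfy $b\in B$ and
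\[
\pm sa\in(\gamma B-b)\cap W=\gamma\big((B-\gamma^{-1}b)\cap W\big).
\]
The set on the right has $(h-1)$--dimensional volume bounded independently of $b$ and $\gamma$. Hence $\nu(O_\gamma)\leq Cs^{-(h-1)}$, and so $\abs G\geq c\,s^{h-1}$.

For $\gamma\in G$, choose $(y,w),(y',w)\in O$ with $n_{\pm s}y=\gamma y'$, and put $x=u_{\pm1/s}\,y$. By \eqref{bruhat},
\[
g_Tx=\gamma\,n_{\pm1/s}\,r^{\pm1}y'.
\]
If $O$ is small and $T_0$ is large, this gives (i). Write $y(w)=i\beta$. The holonomy of $w$ on $g_tx$ is $\beta(\pm e^{t-T}+ie^{-t})$, which has length at most $\beta\sqrt{1+e^{-2T}}$ for $t\in[0,T]$. Since $\beta$ is close to $\epsilon$, we obtain (ii).
\end{proof}

\subsection{Closing up the excursions}

\begin{proposition}\label{construct}
Suppose $N$ contains a switch $(z,v,w)$ of size $\epsilon_0<\epsilon$. There are a compact set $K'\subset M_1$ and $c>0$ such that
\[
\mathcal N(R,\epsilon,K')\geq c\,e^{(h-1)R}/R\qquad\text{for all large }R.
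\]
If $v$ and $w$ are core curves, then this many geodesics can be chosen so that every surface on each of them has an essential simple closed curve of length less than $\epsilon$.
\end{proposition}

\begin{proof}
Put $z_j=z$ for odd $j$ and $z_j=rz$ for even $j$. The strand $w$ is vertical on $z$. The strand $v$, with its orientation reversed, is vertical on $rz$. Both have length $\epsilon_0$. Let $D$ be a compact neighborhood of $\{z,rz\}$.

Fix a small $\delta>0$, and let $n$ and $\eta_1$ be given by Proposition \ref{closing}. Increasing $n$, we may assume that it is even. Choose $\eta<\delta$ such that, by Lemma \ref{shadow}, any $n$ segments with jumps less than $2\eta$ are shadowed with error less than $\min\{\delta,\eta_1/4\}$. We also require $\eta<\eta_1/4$.

Given a large $R$, put $T_0=(R-1)/n-1$. Apply Proposition \ref{excursion} at $z_j$, using the sign $+$ for odd $j$ and the sign $-$ for even $j$. This gives times $T_j\in[T_0,T_0+1]$ and sets $G_j\subset\Gamma$ for $1\leq j\leq n$. Each $\gamma_j\in G_j$ comes with a point $x_j$ satisfying
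\[
d(x_j,z_j)<\eta,\qquad d(g_{T_j}x_j,\gamma_jz_{j+1})<\eta.
\]
Since $n$ does not depend on $R$, the number of tuples $(\gamma_1,\dotsc,\gamma_n)\in G_1\times\dotsb\times G_n$ is at least $c_1e^{(h-1)R}$.

Fix a tuple, and put $x_j^*=\gamma_1\dotsm\gamma_{j-1}x_j$. The segments of length $T_j$ starting at the points $x_j^*$ have jumps less than $2\eta$. Let $y'$ shadow them, and put $L=S_n\leq R-1$ and $\gamma=\gamma_1\dotsm\gamma_n$. Because $z_{n+1}=z_1$, we have $d(g_Ly',\gamma y')<\eta_1$. Also $y'\in D$, and its orbit visits $D$ at the times $S_0,\dotsc,S_{n-1}$. Proposition \ref{closing} gives $y$ and $\ell\leq R$ with $g_\ell y=\gamma y$.

Rescale $y$ to unit area, so that it projects to a closed geodesic in $M$ of length at most $R$. Every point of this geodesic has a lift within $\delta'$ of one of the $n$ segments, where $\delta'\to0$ as $\delta\to0$. Along each segment, some strand has length less than $e^\eta\epsilon_0$. By Lemma \ref{agy}(i), the closed geodesic is $\epsilon$--thin if $\delta$ was chosen small enough. If the strands are core curves, apply the same lemma to their lengths $l_\alpha$. Core curves are simple, and they are essential in the complement of the marked points by the Gauss--Bonnet theorem. This gives the short curves in the statement.

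For small $\delta$ we also have
\begin{equation}\label{itinerary}
y\in D,\qquad g_{S_j}y\in\gamma_1\dotsm\gamma_jD\quad(1\leq j\leq n).
\end{equation}
In particular the geodesic meets the compact set $K'$ of unit area surfaces in the image of $D$.

It remains to bound the number of tuples that yield a given closed geodesic $\sigma$. Choose at most $R+1$ points on $\sigma$ whose forward segments of length $1$ cover it, and let $D'=g_{[-1,0]}D$. Any $y$ as above has the form $g_t\tilde y$, where $t\in[0,1]$ and $\tilde y\in D'$ is a lift of one of these points. A point of $M$ has boundedly many lifts in the compact set $D'$, so there are $O(R)$ choices for $\tilde y$. By \eqref{itinerary} we have $g_{S_j}\tilde y\in\gamma_1\dotsm\gamma_jD'$. Given $\tilde y$, proper discontinuity leaves boundedly many choices for each product $\gamma_1\dotsm\gamma_j$. Thus $\sigma$ arises from $O(R)$ tuples, and the proposition follows.
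\end{proof}

We can now prove three of the four theorems.

\begin{proof}[Proof of Theorem \ref{main}]
If $M$ is a Teichm\"uller curve, then for small $\epsilon$ the set $\{\sys<\epsilon\}\cap M_1$ lies over disjoint cusp neighborhoods in a finite area hyperbolic orbifold. These contain no closed geodesic. Otherwise $h\geq3$, and we apply Propositions \ref{small}(i) and \ref{construct}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli}]
Flat length extends to a continuous function of a quadratic differential and a measured foliation, and it is positive on non-zero foliations \cite{DLR10}. By compactness, there is $\epsilon>0$ such that no unit area differential over $K$ has an essential simple closed curve of length less than $\epsilon$. Now apply Propositions \ref{small}(ii) and \ref{construct}.
\end{proof}

\begin{remark}\label{rankone}
Take a Teichm\"uller curve in genus $g\geq2$, and let $M$ consist of its surfaces with one freely chosen regular marked point. Then $M$ has rank one and $h=3$, so it contains arbitrarily thin closed geodesics. However, the map $\mathcal M_{g,1}\to\mathcal M_g$ is proper, and every closed geodesic in $M$ projects to one on the Teichm\"uller curve. So a single compact subset of $\mathcal M_{g,1}$ meets all of them. We do not determine which orbit closures of rank one satisfy the conclusion of Theorem \ref{moduli}.
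\end{remark}

\begin{proof}[Proof of Theorem \ref{threshold}]
Let $\alpha=\inf(\VT(q)-\{0\})$. Saddle connections persist and their holonomy vectors vary continuously, so $\alpha$ is also the infimum of the non-zero virtual triangle areas over all of $M_1$. If $\alpha<\epsilon^2$, then there is a switch of size less than $\epsilon$. Proposition \ref{construct} gives an $\epsilon$--thin closed geodesic.

Conversely, suppose $x$ lies on a closed geodesic along which $\sys\leq\epsilon$. The orbit is compact, so $x$ has no horizontal or vertical saddle connection. For each direction $\phi$, let $J_\phi$ be the set of times $t$ at which some saddle connection of $x$ in direction $\phi$ has length at most $\epsilon$ on $g_tx$. The sets $J_\phi$ are compact and form a locally finite cover of $\R$. Since $\R$ is connected, two of them intersect. At a common time there are two non-parallel saddle connections of length at most $\epsilon$. Hence $\alpha\leq\epsilon^2$, which proves the formula.

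For the last assertion, let $Z$ be the set of $x\in Q_1$ such that $\VT(x)$ is disjoint from $(0,\epsilon^2)$. This set is closed and $\SL$--invariant. By Theorem \ref{EMM} it is a finite union of orbit closures, and by Proposition \ref{small}(i) each of them is a Teichm\"uller curve. If $M$ has no $\epsilon$--thin closed geodesic then $M_1\subset Z$, so $M$ is one of these curves.
\end{proof}

\section{The entropy at infinity}

Propositions \ref{small}(i) and \ref{construct} show that $h_\infty(M)\geq h-1$ when $M$ is not a Teichm\"uller curve. The rest of Theorem \ref{entropy} is a consequence of the next proposition. Its proof is the usual comparison of periodic orbits with volume, combined with Theorem \ref{athreya}.

\begin{proposition}\label{upper}
For each $\theta>0$ there is $\epsilon>0$ such that, for every compact $K'\subset M_1$, there is $C$ with
\[
\mathcal N(R,\epsilon,K')\leq Ce^{(h-1+\theta)R}\qquad\text{for all }R\geq 0.
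\]
\end{proposition}

\begin{proof}
Take $\epsilon_0$ from Theorem \ref{athreya}, and put $\epsilon=\epsilon_0/10$. By properness, there is a compact set $D\subset N$ of unit area surfaces such that $\Gamma D$ contains the preimage of $K'$. Choose $\beta\in(0,1/40)$ so that the closed $4\beta$--neighborhood of $D$ lies in a compact, rotation invariant set $D'$ on which the area is between $1/2$ and $2$.

Fix $T\geq0$. Consider an $\epsilon$--thin closed geodesic $\sigma$ that meets $K'$ and has length $\ell\in(T,T+1]$. Choose $x\in D$ over $\sigma$, so that $g_\ell x\in\Gamma D$. Define
\[
B_\sigma=\{x+c+ic' : c,c'\in V,\ \norm{e^\ell c}_{g_\ell x}\leq\beta,\ \norm{c'}_x\leq\beta\}.
\]
By Lemma \ref{agy}(ii) and (iv), these points exist, and each $y\in B_\sigma$ satisfies $d(g_ty,g_tx)\leq4\beta$ for $0\leq t\leq\ell$. Since $\Gamma$ preserves Lebesgue measure on $V$, the unit balls of the norms at the points of $\Gamma D$ have volumes bounded below. Therefore
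\[
m(B_\sigma)\geq c_1e^{-hT}.
\]

By Lemma \ref{agy}(i), the set $B_\sigma$ is contained in
\[
Y_T=\big\{y\in D':\sys(g_ty)<\epsilon_0\sqrt{\area(y)}\ \text{ for }0\leq t\leq T\big\}.
\]
The measure $m$ is rotation invariant. Averaging Theorem \ref{athreya} over $D'$ thus gives
\[
m(Y_T)\leq C_1e^{-(1-\theta)T}.
\]

Finally, the sets $B_\sigma$ have bounded overlap. In $\widetilde Q$ we have $g_\ell x=\varphi x$ for some pseudo-Anosov $\varphi\in\Mod$. This element determines $\sigma$ up to a sign, by uniqueness of its invariant foliations. If $y\in B_\sigma$, then $\varphi^{-1}g_Ty$ lies in a compact subset of $\widetilde Q$ that depends only on $D'$. For a given $y$, proper discontinuity allows only boundedly many such $\varphi$.

Comparing volumes, the number of geodesics $\sigma$ with length in $(T,T+1]$ is $O(e^{(h-1+\theta)T})$. Summing over integers $0\leq T\leq R$ completes the proof.
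\end{proof}

\begin{thebibliography}{EMM15}
\small

\bibitem[AAE$^+$21]{AAE21}
H.~Al-Saqban, P.~Apisa, A.~Erchenko, O.~Khalil, S.~Mirzadeh, and C.~Uyanik, \emph{Exceptional directions for the Teichm\"uller geodesic flow and Hausdorff dimension}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[AG13]{AG13}
A.~Avila and S.~Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. \textbf{178} (2013).

\bibitem[AGY06]{AGY06}
A.~Avila, S.~Gou\"ezel, and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{104} (2006).

\bibitem[AM22]{AM22}
P.~Apisa and H.~Masur, \emph{Divergence on average directions of Teichm\"uller geodesic flow}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[Ath06]{Ath06}
J.~S. Athreya, \emph{Quantitative recurrence and large deviations for Teichm\"uller geodesic flow}, Geom. Dedicata \textbf{119} (2006).

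\bibitem[DLR10]{DLR10}
M.~Duchin, C.~J. Leininger, and K.~Rafi, \emph{Length spectra and degeneration of flat metrics}, Invent. Math. \textbf{182} (2010).

\bibitem[EM01]{EM01}
A.~Eskin and H.~Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems \textbf{21} (2001).

\bibitem[EMi11]{EMi11}
A.~Eskin and M.~Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. \textbf{5} (2011).

\bibitem[EMM15]{EMM15}
A.~Eskin, M.~Mirzakhani, and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL$ action on moduli space}, Ann. of Math. \textbf{182} (2015).

\bibitem[EMR19]{EMR19}
A.~Eskin, M.~Mirzakhani, and K.~Rafi, \emph{Counting closed geodesics in strata}, Invent. Math. \textbf{215} (2019).

\bibitem[For02]{For02}
G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002).

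\bibitem[FTT18]{FTT18}
M.~Forester, R.~Tang, and J.~Tao, \emph{Veech surfaces and simple closed curves}, Israel J. Math. \textbf{223} (2018).

\bibitem[Ham24]{Ham24}
U.~Hamenst\"adt, \emph{Periodic orbits in the thin part of strata}, J. Reine Angew. Math. \textbf{809} (2024).

\bibitem[SW10]{SW10}
J.~Smillie and B.~Weiss, \emph{Characterizations of lattice surfaces}, Invent. Math. \textbf{180} (2010).

\bibitem[Wri14]{Wri14}
A.~Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. \textbf{18} (2014).

\bibitem[Wri15]{Wri15}
A.~Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. \textbf{19} (2015).

\end{thebibliography}

\end{document}
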